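\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{On local formulas for continuous valuations on convex bodies.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\RR{\mathbb{R}}
\def\eps{\varepsilon}
\def\ca{{\cal A}}
\def\cc{{\cal C}}
\def\ce{{\cal E}}
\def\ck{{\cal K}}
\def\car{{\cal R}}
\def\ct{{\cal T}}
\def\pt{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\qed{ Q.E.D. }
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\Cof}{Cof}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
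\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We show that a translation invariant valuation of any degree $1\le k\le n-1$ on convex bodies in $\RR^n$ is an absolutely convergent series of integrals against mixed area measures, provided that its modulus of continuity satisfies the Dini condition. For merely continuous valuations this fails in every degree $2\le k\le n-2$: a generic one has no absolutely bounded formula as a sum over faces of polytopes, and it is not the total mass of a curvature measure. This answers a question of W. Weil. In the same degrees there are monotone valuations which are not integrals of mixed volumes.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction.}

This paper deals with the formulas by which a continuous translation invariant valuation on convex bodies can be expressed. We prove a representation theorem which holds in every degree under a mild assumption on the modulus of continuity. We then show that without this assumption some valuations have no local formula at all, and we determine the degrees in which they occur. The main results are Theorems \ref{T:dini}, \ref{T:nonlocal} and \ref{T:monotone}.

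Let $\ck(\RR^n)$, $n\ge2$, be the space of convex bodies (non-empty convex compact sets) with the Hausdorff metric $d_H$, and let $B$ be the unit ball. We write $V$ for mixed volumes and $S$ for mixed area measures.

\begin{definition}
A function $\phi\colon\ck(\RR^n)\to\RR$ is a \emph{valuation} if $\phi(K\cup L)+\phi(K\cap L)=\phi(K)+\phi(L)$ whenever $K\cup L$ is convex. The continuous translation invariant valuations which are homogeneous of degree $k$ form a Banach space $\Val_k=\Val_k(\RR^n)$ with the norm $\|\phi\|=\sup_{K\subset B}|\phi(K)|$.
\end{definition}

By a theorem of P. McMullen \cite{mc83}, every $\phi\in\Val_k$ is given on polytopes by
\begin{equation}\label{E:faces}
\phi(P)=\sum_{\dim F=k}\lambda(N(P,F))\vol_k(F).
\end{equation}
Here $N(P,F)$ is the normal cone of $P$ at the face $F$, and $\lambda$ is an \emph{angle function}, that is, a function of $(n-k)$-dimensional convex polyhedral cones which is additive when a cone is cut by a hyperplane. The function $\lambda$ is not unique. Alesker \cite{al-ext} studied the angle functions obtained by integrating a function on a flag manifold. He showed that the resulting sums need not extend continuously to $\ck(\RR^n)$, and that every smooth even valuation arises from them. The extension problem was taken further in \cite{hhw}, \cite{wannerer}.

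Behind it stands the problem of describing $\Val_k$. The spaces $\Val_0$ and $\Val_n$ are spanned by the constant $1$ and by the volume, and $\Val_{n-1}$ consists of the integrals of continuous functions against the surface area measure \cite{mc80}. In the other degrees mixed volumes span a dense subspace, by Goodey and Weil \cite{goodey-weil} for $k=1$ and by Alesker \cite{al-gafa} in general. Knoerr \cite{knoerr} proved that every smooth valuation is a finite linear combination of mixed volumes; see also \cite{knoerr-area}. Our first theorem is an exact representation which requires almost no regularity. For $\phi\in\Val_k$, $k\ge1$, put
$$\omega_\phi(t)=\sup\{|\phi(K)-\phi(L)|:K,L\subset B,\ d_H(K,L)\le t\},\qquad
\|\phi\|_D=\int_0^1\frac{\omega_\phi(t)}{t}\,dt.$$

\begin{theorem}\label{T:dini}
Let $1\le k\le n-1$, and let $\phi\in\Val_k$ satisfy $\|\phi\|_D<\infty$. Then there are $f_i\in C(S^{n-1})$ and smooth positively curved bodies $L_i\subset B$ such that for all $K\in\ck(\RR^n)$
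\begin{equation}\label{E:series}
\phi(K)=\sum_{i=1}^\infty\int_{S^{n-1}}f_i\,dS(K[k],L_i[n-1-k];\cdot),\qquad \sum_{i=1}^\infty\|f_i\|_\infty<\infty .
\end{equation}
The last sum can be bounded by $C\|\phi\|_D$, where $C$ depends only on $n$.
\end{theorem}

\begin{remark}
(1) The theorem applies to all H\"older continuous valuations, whatever the exponent, and also when $\omega_\phi(t)=O(|\log t|^{-1-\eps})$.

(2) The point is the convergence of $\sum\|f_i\|_\infty$. A series which merely converges in $\Val_k$ exists for every $\phi$ by \cite{al-gafa}.

(3) The Dini condition is sufficient but not necessary, as the case $k=n-1$ shows. We do not know whether it is the best condition on $\omega_\phi$ when $2\le k\le n-2$.
\end{remark}

There are two weaker senses in which a valuation may have a local formula.

\begin{definition}
(1) A \emph{curvature measure} assigns to each $K\in\ck(\RR^n)$ a finite signed measure $\Phi(K,\cdot)$ on $\RR^n$. It is required to be weakly continuous in $K$, to commute with translations, and to satisfy $\Phi(K,\cdot)=\Phi(L,\cdot)$ on every open set $U$ with $K\cap U=L\cap U$. A valuation is \emph{local} if it has the form $K\mapsto\Phi(K,\RR^n)$.

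(2) A valuation $\phi\in\Val_k$ is \emph{summable} if
$$\var(\phi):=\inf_\lambda\ \sup_{P\subset B}\ \sum_{\dim F=k}|\lambda(N(P,F))|\vol_k(F)<\infty,$$
where $\lambda$ runs over all angle functions satisfying (\ref{E:faces}). No continuity or measurability of $\lambda$ is assumed.
\end{definition}

A series (\ref{E:series}) is local, and a local valuation is summable (Lemma \ref{L:implications}). Every element of $\Val_k$ which comes from a bounded function on the flag manifold as in \cite{al-ext} is summable too. Local valuations were introduced by Weil for the needs of translative integral geometry. He asked in \cite{weil} whether every continuous translation invariant valuation is local. Curvature measures have recently been studied by Schuhmacher and Wannerer \cite{sw}. The next theorem answers Weil's question in all degrees.

\begin{theorem}\label{T:nonlocal}
(1) Let $2\le k\le n-2$. The summable valuations form a meagre subset of $\Val_k$, and also of its even and of its odd part. In particular a generic $\phi\in\Val_k$ is not local and has no representation (\ref{E:series}).

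(2) If $k\in\{0,1,n-1,n\}$, then every $\phi\in\Val_k$ is local.
\end{theorem}

Thus a typical valuation of intermediate degree stays bounded on the polytopes in $B$ only through cancellation between the terms of (\ref{E:faces}), however $\lambda$ is chosen.

A valuation is \emph{monotone} if $\phi(K)\le\phi(L)$ for $K\subset L$. Firey \cite{firey} and McMullen \cite{mc90} proved that monotone translation invariant valuations of degrees $1$ and $n-1$ are mixed volumes. In the remaining degrees even a much weaker statement is false.

\begin{theorem}\label{T:monotone}
Let $2\le k\le n-2$. There is a monotone $\psi\in\Val_k$ which is not a pointwise limit of finite sums $\sum_ic_iV(\cdot[k],L_{i,1},\dots,L_{i,n-k})$ with $L_{i,j}\subset B$ and with $\sum_i|c_i|$ bounded. In particular $\psi$ is not the integral of such mixed volumes against a finite signed measure.
\end{theorem}

\begin{remark}
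Integrals of mixed volumes were studied by Dang and Xiao \cite{dang-xiao}. The closest earlier phenomenon known to us is the example of Babaee and Huh \cite{babaee-huh} of a positive closed current which is not a limit of effective cycles. In Theorem \ref{T:monotone} coefficients of both signs are allowed.
\end{remark}

All three theorems come down to one question. A formal linear combination of smooth convex bodies has a curvature tensor at each point of the sphere. If this tensor is positive everywhere, is the value of $\phi$ on the combination bounded in terms of the mass of the tensor? We show that it is if $\|\phi\|_D<\infty$, and that in general it is not.

Several tools come from elsewhere. Pairing a positive tensor with the solution of a Monge--Amp\`ere equation is the idea of Serre's compensated integrability \cite{serre}. The covering in Section \ref{S:dini} is a version of the cap covering of B\'ar\'any and Larman \cite{barany-larman}, built from the metric of the entropic barrier \cite{bubeck-eldan}, and the smoothing there is de Rham's \cite{derham}. Cutting two bodies by parallel planes goes back to Hadwiger and Ohmann \cite{hadwiger-ohmann}.

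Section \ref{S:reminder} collects background. In Section \ref{S:main} we deduce the main results from two statements whose proofs are postponed. The first is the estimate under the Dini condition, proved in Section \ref{S:dini}. The second concerns the case $n=4$, $k=2$. It is reduced in Section \ref{S:four} to a theorem on convex functions of three variables, which is proved in Section \ref{S:three}.

\section{Reminder on mixed volumes and Hessians.}\label{S:reminder}

Our general reference is \cite{schneider}. The letters $C,c$ denote positive constants which depend only on the dimension unless indicated otherwise.

Let $W$ be a Euclidean space of dimension $m$. We multiply elements of the spaces $\Lambda^{p,q}=\Lambda^pW\otimes\Lambda^qW$ factor by factor. The symmetric matrices lie in $\Lambda^{1,1}$ and generate a commutative graded algebra $\bigoplus_j\ca^j(W)$. We identify $\Lambda^{m,m}$ with $\RR$ so that $X^m=\det X$; then $X_1\cdots X_m$ is the mixed discriminant. Put $\bar\xi=\xi\otimes\xi$. The space $\ca^j$ is spanned by the powers $X^j$ with $X>0$, and also by the \emph{elementary} elements $\bar\xi_1\cdots\bar\xi_j$. The Hodge star, applied in both factors, exchanges the elementary elements of degrees $j$ and $m-j$. Hence $\ca^j\times\ca^{m-j}\to\RR$ is a perfect pairing. We call $T\in\ca^j$ \emph{positive} if its products with all elementary elements of degree $m-j$ are non-negative. The power $I^{m-j}$ of the identity is the rotation average of an elementary element, so
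\begin{equation}\label{E:trace}
|T|\le C\,TI^{m-j}\quad\text{for positive }T.
\end{equation}
Functions with values in $\Lambda^{p,q}$ are regarded as $p$-forms with values in $\Lambda^qW$; compare \cite{berndtsson}. The exterior derivative and pull-backs act on the first factor only. Thus $D^2f=d(\nabla f)$.

For convex functions on $\RR^m$ the product $D^2v_1\cdots D^2v_m$ is defined as a non-negative measure, the mixed Monge--Amp\`ere measure \cite{passare}. It is local and weakly continuous under locally uniform convergence. Its mass at a point $x$ is $V(\pt v_1(x),\dots,\pt v_m(x))$. For Lipschitz functions its total mass is the mixed volume of the \emph{slope bodies} $\overline{\pt v_i(\RR^m)}$. The absolutely continuous part of $(D^2v)^m$ has density $\det D^2v$, where the Hessian is taken almost everywhere in the sense of Alexandrov \cite[Chapter 4]{villani}. We write $\cc(K)$ for the set of convex functions whose slope body is contained in $K$. We shall often use the function $H\in\cc(B)$ given by
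$$H(x)=|x|^2/2\ \text{ for }|x|\le1,\qquad H(x)=|x|-1/2\ \text{ for }|x|\ge1.$$

Functions on $S^{n-1}$ are extended to $\RR^n$ by homogeneity of degree one. Let $R(f)(u)$ be the restriction of $D^2f(u)$ to $u^\perp$, and let $R_K=R(h_K)$, where $h_K$ is the support function. We call $K$ \emph{smooth} if $h_K$ is smooth on the sphere and $R_K>0$. For smooth bodies $dS(K_1,\dots,K_{n-1};u)=R_{K_1}\cdots R_{K_{n-1}}du$. Put $f'(x)=f(x,1)$ for $x\in\RR^{n-1}$. If $f$ vanishes outside the upper hemisphere, then
\begin{equation}\label{E:chart}
\int_{S^{n-1}}f\,R(f_1)\cdots R(f_{n-1})=\int_{\RR^{n-1}}f'\,D^2f_1'\cdots D^2f_{n-1}'.
\end{equation}

A \emph{field} of degree $j$ is a continuous map $u\mapsto\beta(u)\in\ca^j(u^\perp)$ on the sphere. We put
$$\|\beta\|_*=\sup\Big\{\int_{S^{n-1}}|\beta R_K^{n-1-j}|:\ K\subset B\text{ smooth}\Big\}.$$
From now on $k'=n-1-k$. A field $\beta$ of degree $k'$ defines a continuous translation invariant $(n-1)$-form on $\RR^n\times S^{n-1}$ whose pull-back under $u\mapsto(\nabla h_K(u),u)$ is $\beta R_K^k\,du$. Integrating this form over the parts of the normal cycle which lie above Borel subsets of $\RR^n$ gives a curvature measure $\Phi_\beta$ (see \cite[Section 2]{sw}). Its total mass $\phi_\beta$ belongs to $\Val_k$, and $\phi_\beta(K)=\int\beta R_K^k$ for smooth $K$. The terms of (\ref{E:series}) correspond to $\beta=f_iR_{L_i}^{k'}$, for which $\|\beta\|_*\le C\|f_i\|_\infty$.

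\begin{lemma}\label{L:implications}
(1) If $\sum_j\|\beta_j\|_*<\infty$, then $\sum_j\phi_{\beta_j}$ is local.

(2) Every local $\phi\in\Val_k$ is summable.
\end{lemma}
{\bf Proof.} (1) The total variation of $\Phi_\beta(K,\cdot)$ is at most $t^k\|\beta\|_*$ for smooth $K\subset tB$, hence for all $K\subset tB$. So $\sum\Phi_{\beta_j}$ converges in variation, uniformly on bounded sets, to a curvature measure.

(2) By Kiderlen and Weil \cite{kiderlen-weil} (see also \cite[Section 3]{sw}), a curvature measure is given on polytopes by $\sum_j\sum_{\dim F=j}\lambda_j(N(P,F))\vol_j(F\cap\cdot)$, where the $\lambda_j$ are angle functions. By homogeneity $\lambda_k$ satisfies (\ref{E:faces}). The variation of $\Phi(K,\cdot)$ is bounded on the compact set $\{K\subset B\}$ by the Banach--Steinhaus theorem. \qed

\medskip
Every $\phi\in\Val_k$ has a polarization $\phi(f_1,\dots,f_k)$. It is multilinear on differences of support functions, and each of its values is a finite linear combination of values of $\phi$ on Minkowski sums. Let $\Val_k^{sm}$ be the span of the valuations $V(\cdot[k],L[n-k])$ with $L$ smooth. By \cite{knoerr}, it contains every smooth vector for the action of $GL_n(\RR)$ on $\Val_k$.

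\section{Proof of the main results.}\label{S:main}

We fix $1\le k\le n-1$. The first lemma is used for the positive and for the negative results.

\begin{lemma}\label{L:duality}
If $\alpha$ and $\beta$ are fields of degrees $k$ and $k'$, then $\int|\alpha\beta|\le C\|\alpha\|_*\|\beta\|_*$.
\end{lemma}
{\bf Proof.} For $X>0$ let $|\alpha|_X=\max\{|\alpha\bar\xi_1\cdots\bar\xi_{k'}|:\bar\xi_i\le X\}$, and define $|\beta|_X$ in the same way. Then
\begin{equation}\label{E:pointwise}
|\alpha\beta|\det X\le C|\alpha|_X|\beta|_X.
\end{equation}
Indeed, both sides transform alike under linear maps, and $|\cdot|_I$ is a norm.

We claim that $\int|\alpha|_{R_L}\le C\|\alpha\|_*$ for smooth $L\subset B$. Choose finitely many smooth functions $0\le\chi_l\le1$ with small disjoint supports, whose sum is $1$ outside a set of small measure. At one point of the support of $\chi_l$ choose vectors $\xi_{l,i}$ which realize $|\alpha|_{R_L}$, and let $s_{l,i}(u)=\la\xi_{l,i},u\ra$. For $q$ large and $t_i\in[0,2\pi]$ put $w_i=q^{-2}\sum_l\chi_l\cos(qs_{l,i}+t_i)$ on the sphere. With spherical gradients,
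$$R(w_i)=-\sum_l\chi_l\cos(qs_{l,i}+t_i)\,\overline{\nabla s_{l,i}}+O(1/q).$$
So $h_L+w_i/4$ is the support function of a smooth body in $2B$, and by polarization $\int|\alpha R(w_1)\cdots R(w_{k'})|\le C\|\alpha\|_*$. Average over the $t_i$, let $q\to\infty$, and then refine the $\chi_l$. This gives the claim. It holds for $\beta$ as well.

Let $J=\int|\alpha\beta|>0$. Choose a smooth even function $p\ge1+|\alpha\beta|/J$ with $\int p\le C$. By the solution of the Minkowski problem \cite{cheng-yau} there is a smooth body $L$ with $\det R_L=p$. Its surface area, and hence its volume, is at most $C$, while its projections to hyperplanes have volume at least $c$. Therefore a translate of $L$ lies in $CB$. By (\ref{E:pointwise}), $|\alpha\beta|^2\le CJ|\alpha|_{R_L}|\beta|_{R_L}$. Taking square roots and using the Cauchy--Schwarz inequality, we get $J\le C(J\|\alpha\|_*\|\beta\|_*)^{1/2}$. \qed

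\begin{lemma}\label{L:decompose}
Every field $\beta$ of degree $k'$ is a finite sum $\sum f_iR_{L_i}^{k'}$ with $L_i\subset B$ smooth and $\sum\|f_i\|_\infty\le C\|\beta\|_*$.
\end{lemma}
{\bf Proof.} Let $Z$ be the convex hull of the fields $fR_L^{k'}$ with $\|f\|_\infty\le1$ and $L\subset B$ smooth. Finitely many fields $R_L^{k'}$ span all fibres, so $Z$ is a neighbourhood of zero for the uniform norm. Consider a continuous linear functional which is at most $1$ on $Z$. Its averages over $SO(n)$ against a smooth approximate identity are given by fields $\alpha$ of degree $k$ with $\|\alpha\|_*\le1$. By Lemma \ref{L:duality} its value at $\beta$ is at most $C\|\beta\|_*$. By the Hahn--Banach theorem $\beta\in C\|\beta\|_*\overline Z$, and $\overline Z\subset2Z$. \qed

\medskip
A \emph{cycle} is a field of the form $T=\sum_jc_jR_{K_j}^k$, with finitely many smooth bodies $K_j$. It is \emph{positive} if it is positive at each point. We put $\mass(T)=\int TI^{k'}$. Each $\phi\in\Val_k^{sm}$ equals some $\phi_\beta$, so the number $\phi(T):=\sum_jc_j\phi(K_j)=\int\beta T$ is well defined. The following estimate is proved in Section \ref{S:dini}.

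\begin{proposition}\label{P:dini}
For every $\phi\in\Val_k^{sm}$ and every positive cycle $T$ one has $|\phi(T)|\le C\|\phi\|_D\mass(T)$.
\end{proposition}

\begin{lemma}\label{L:lift}
Let $\phi\in\Val_k^{sm}$ and $\kappa>0$. If $|\phi(T)|\le\kappa\mass(T)$ for all positive cycles, then $\phi=\phi_\beta$ for a field $\beta$ with $\|\beta\|_*\le C\kappa$.
\end{lemma}
{\bf Proof.} The functional $\phi+\kappa\mass$ is non-negative on positive cycles, and the cycle $I^k$ is an interior point of the cone of positive fields. By the M. Riesz extension theorem, the functional extends to a continuous one which is non-negative on all positive fields of degree $k$. Average it over $SO(n)$ against a smooth probability density concentrated near the identity. The result is given by a field $\beta_1$ with $\beta_1R_K^k\ge0$ everywhere, for all smooth $K$. Hence $\|\beta_1\|_*=\sup_{K\subset B}\int\beta_1R_K^k\le C\kappa$.

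Write $\phi=\phi_{\beta_0}$, and let $\tilde\beta_0$ be the same average of $\beta_0$. The fields $\beta_1$ and $\tilde\beta_0+\kappa I^{k'}$ define the same valuation, and $\beta_0-\tilde\beta_0$ is uniformly as small as we please. Take $\beta=\beta_1-\kappa I^{k'}+\beta_0-\tilde\beta_0$. \qed

\medskip
{\bf Proof of Theorem \ref{T:dini}.} The function $\omega_\phi$ is subadditive, as one sees from Minkowski combinations, and $\|\phi\|\le\omega_\phi(1)\le C\|\phi\|_D$. Averaging over $GL_n(\RR)$ against a smooth approximate identity gives $\phi^\eps\in\Val_k^{sm}$ with $\|\phi-\phi^\eps\|\to0$ and $\omega_{\phi^\eps}\le C\omega_\phi$. By dominated convergence $\|\phi-\phi^\eps\|_D\to0$. Hence $\phi=\sum\phi_j$ with $\phi_j\in\Val_k^{sm}$ and $\sum\|\phi_j\|_D\le2\|\phi\|_D$. Apply Proposition \ref{P:dini} and Lemmas \ref{L:lift} and \ref{L:decompose} to each $\phi_j$. \qed

\medskip
{\bf Proof of Theorem \ref{T:nonlocal}(2).} The volume is local, and for $k=0$ and $k=n-1$ every valuation has the form $\phi_\beta$. For $k=1$ a positive cycle is $R_K$ for a convex body $K$, and its mass is proportional to the mean width of $K$. So Lemma \ref{L:lift} applies with $\kappa=C\|\phi\|$. Write a given valuation as $\sum\phi_j$ with $\phi_j\in\Val_1^{sm}$ and $\sum\|\phi_j\|<\infty$, and use Lemma \ref{L:implications}. \qed

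\medskip
The negative results rest on the next statement, proved in Section \ref{S:four}.

\begin{proposition}\label{P:four}
(1) There is a bounded sequence $\phi_j\in\Val_2(\RR^4)$ with $\var(\phi_j)\to\infty$. It can be chosen to consist of even valuations, or of odd ones.

(2) There are a bounded sequence of monotone $\psi_j\in\Val_2(\RR^4)$ and functionals $\ell_j$ on $\Val_2(\RR^4)$, each a finite linear combination of evaluations at bodies, such that $\ell_j(\psi_j)\to\infty$ and $|\ell_j(V(\cdot,\cdot,L,L))|\le1$ for all $L\subset B$.
\end{proposition}

Let $2\le k\le n-2$ and write $\RR^n=\RR^4\times\RR^{k-2}\times\RR^{n-k-2}$. For $\phi\in\Val_2(\RR^4)$ define
$$(\ce\phi)(K)=\int_{\RR^{k-2}}\phi(\{x:(x,y,z)\in K\text{ for some }z\})\,dy,$$
where $\phi(\emptyset)=0$. This is a bounded operator into $\Val_k(\RR^n)$ which preserves parity and monotonicity. For $\psi\in\Val_k(\RR^n)$ let $(\car\psi)(K)$ be the coefficient of $t^2$ in the polynomial $\psi(tK\times[0,1]^{k-2}\times\{0\})$. Then $\car\ce$ is the identity of $\Val_2(\RR^4)$.

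\medskip
{\bf Proof of Theorem \ref{T:nonlocal}(1).} If $\lambda$ represents $\psi$, then $N\mapsto\lambda(N\times\{0\}\times\RR^{n-k-2})$ represents $\car\psi$. Hence $\var(\car\psi)\le C\var(\psi)$. So $\ce\phi_j$ is a bounded sequence with $\var(\ce\phi_j)\to\infty$.

The summable valuations form a Banach space under the norm $\var\ge\|\cdot\|$. Indeed, every $(n-k)$-dimensional polyhedral cone is a normal cone of some polytope, so for a series with $\sum\var<\infty$ nearly optimal angle functions can be summed cone by cone. If the inclusion of this Banach space into $\Val_k$ had a non-meagre image, it would be an isomorphism by the open mapping theorem. We have just seen that it is not. The same argument applies within each parity. \qed

\medskip
{\bf Proof of Theorem \ref{T:monotone}.} Let $L\subset B$. Project $L$ to $\RR^4\times\RR^{n-k-2}$, and let $L_z\subset\RR^4$ be the fibres of the projected body. By the projection formula for mixed volumes and Fubini's theorem, $\car$ maps $V(\cdot[k],L[n-k])$ to a constant multiple of $\int V(\cdot,\cdot,L_z,L_z)\,dz$. By polarization, the functionals $\ell_j\circ\car$ are uniformly bounded on all $V(\cdot[k],L_1,\dots,L_{n-k})$ with $L_i\subset B$.

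If the theorem were false, $\sup_j|\ell_j(\car\psi)|$ would be finite for every monotone $\psi\in\Val_k$. It would then be finite for $\psi=\sum_ic_i\ce\psi_i$ whenever $\sum|c_i|<\infty$. The Banach--Steinhaus theorem would give $\sup_{i,j}|\ell_j(\psi_i)|<\infty$, a contradiction. \qed

\section{Values on positive cycles.}\label{S:dini}

In this section we prove Proposition \ref{P:dini}. We write $\phi(T)$ as an integral over $\RR^n$ and estimate it on dyadic shells, using a metric adapted to $T$.

Let $\phi=\sum_lc_l'V(\cdot[k],L_l[n-k])$ and $T=\sum_jc_jR_{K_j}^k$, where all bodies are smooth and contain $0$ in the interior. On $\RR^n$ put
$$\Omega=\sum_lc_l'(D^2h_{L_l})^{n-k},\qquad T=\sum_jc_j(D^2h_{K_j})^k,\qquad \eta=\sum_jc_j\nabla h_{K_j}(D^2h_{K_j})^{k-1}.$$
These forms are homogeneous, locally integrable, and smooth off the origin. In the sense of distributions $d\Omega=0$ and $T=d\eta$. At $x\ne0$ both $\Omega$ and $T$ lie in the algebra of $x^\perp$. Hence $\Omega T=0$ there, and $T(x)$ is positive also as an element of $\ca^k(\RR^n)$.

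Define $\psi(L)=\sum_jc_jV(K_j[k],L[n-k])$ and $\psi(\emptyset)=0$. Since $\psi(B)=\mass(T)/n$, we may assume $\psi(B)=1$. For every Lipschitz convex $f$ the measure $T(D^2f)^{n-k}$ is non-negative: this is clear for smooth $f$ and follows in general by approximation. Its total mass is the value of $\psi$ on the slope body of $f$, and its mass at $0$ is $\psi(\pt f(0))$. Taking $f=\max(h_{L'},h_L-1)$ with $L'\subset L$, we see that $\psi$ is monotone.

Choose $L\subset B$ which maximizes $2\vol(L)/\vol(B)-\psi(L)$. The maximum is at least $1$. Hence $\vol(L)\ge\vol(B)/2$, and
\begin{equation}\label{E:cheeger}
\psi(L)-\psi(L')\le C\vol(L\setminus L')\quad\text{for all convex compact }L'\subset L,
\end{equation}
including $L'=\emptyset$. Move the centroid of $L$ to $0$, so that $cB\subset L\subset2B$. Put
$$\Lambda(x)=\log\Big(\frac1{\vol(L)}\int_Le^{\la x,y\ra}dy\Big),\qquad g=D^2\Lambda=\theta^{\top}\theta,$$
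where $\theta(x)$ is upper triangular with positive diagonal.

The \emph{adapted coordinates} at $a\in\RR^n$ are given by $x\mapsto\theta(a)x$. Bodies are transformed by the inverse transpose map, and forms are transformed like products of Hessians. Under this change volumes, mixed volumes, and integrals of $(n,n)$-forms are all multiplied by the same factor, so (\ref{E:cheeger}) remains true. The triangular factor of $g$ becomes $\theta(x)\theta(a)^{-1}$. In this section $\|x\|$ is the original Euclidean norm, while $|\cdot|$ and $I$ refer to adapted coordinates.

\begin{lemma}\label{L:adapted}
There is $r>0$, depending only on $n$, such that the following holds in the adapted coordinates at any point $a$, with $Q=\{|x-a|\le10r\}$.

(1) On $Q$ one has $I/2\le g\le2I$, and the derivatives of $g$ of each order are bounded by a constant depending only on $n$ and the order.

(2) $|a|\le C$, and $\|x\|\le C(1+\|a\|)|x|$ for all $x$. If $\|a\|\ge1$, then $|a|\ge100r$ and $\|a\|/2\le\|x\|\le2\|a\|$ on $Q$.

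(3) $\int_Q|T|\le C$.
\end{lemma}
{\bf Proof.} The derivatives of $\Lambda$ at $a$ are the cumulants of the log-concave probability density $p$ proportional to $e^{\la a,y\ra}1_L(y)$. In adapted coordinates $p$ has identity covariance. For this proof translate $L$ so that $p$ has mean zero. Such a density satisfies $p(y)\ge c$ for $|y|\le c$ and $p\le C$ \cite[Section 5]{lovasz}; by log-concavity $p(y)\le Ce^{-c|y|}$. So the cumulants are bounded. Thus at every point the derivatives of $g$ are bounded with respect to $g$ itself, and (1) follows by integrating along segments.

On $L$ we have $p(y)=p(0)e^{\la a,y\ra}$. Hence $L\supset\{|y|\le c\}$, $|a|\le C$, and $|y|\le C$ on the cap $L^+=L\cap\{\la a,y\ra\ge-1\}$. The cap contains $L/(1+4\|a\|)$, and so it contains a ball of radius $c/(1+\|a\|)$ for the original metric. By duality $\|x\|\le C(1+\|a\|)|x|$. The rest of (2) follows if $r$ is small.

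Let $L'=L\cap\{\la a,y\ra\le-1\}$. For $y\in L'$ the point $y/|\la a,y\ra|$ lies in $L^+$, so $|y|\le C|\la a,y\ra|$. Hence $h_{L'}\le-1/2$ on $Q$ if $r$ is small. Put
$$f(x)=\max\big(h_{L'}(x),\ c_1H(x-a)-1/4\big),$$
with $h_\emptyset=-\infty$. If the constant $c_1$ is small, then $f\in\cc(L)$ and $D^2f=c_1I$ on $Q$; moreover $f=h_{L'}$ near $0$ when $L'\ne\emptyset$. Therefore
$$\psi(L')+c_1^{n-k}\int_QTI^{n-k}\le\psi(L).$$
Now (3) follows from (\ref{E:cheeger}), from $\vol(L^+)\le C$, and from (\ref{E:trace}). \qed

\medskip
Choose a maximal set of points $a_i$ whose mutual distances in the Riemannian metric $g$ are at least $r/2$. Let $Q_i(s)$ be the ball of radius $s$ about $a_i$ in the coordinates adapted at $a_i$, and let $Q_i=Q_i(2r)$. Norms on these balls are always taken in these coordinates. By Lemma \ref{L:adapted}(1) the balls $Q_i(r)$ cover $\RR^n$. For the same reason a set of bounded $g$-diameter contains boundedly many $a_i$, and the values of $g$ on it are comparable. There is thus a partition of unity $\chi_i$, supported in $Q_i$, with $\|\chi_i\|_{C^2}\le C$. Put
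$$J_0=\{i:\|a_i\|<1\},\qquad J_m=\{i:2^{m-1}\le\|a_i\|<2^m\}\quad(m\ge1).$$

\begin{lemma}\label{L:shell}
Let $\Theta_i$ be $(k,k)$-forms supported in $Q_i$ with $\|\Theta_i\|_{C^2}\le1$. Then for every $m\ge0$
$$\sum_{i\in J_m}\Big|\int_{\RR^n}\Omega\Theta_i\Big|\le C\omega_\phi(2^{-m}).$$
\end{lemma}
{\bf Proof.} Let $m\ge1$. We first express each term through $\phi$. Rotate the adapted coordinates so that $a_i$ lies on the positive $x_n$-axis. By homogeneity $\Omega(sp,s)$ equals $s^{k-n}$ times a linear function, depending polynomially on $p\in\RR^{n-1}$, of
$$\Omega'(p)=\sum_lc_l'(D^2h_{L_l}'(p))^{n-k}\in\ca^{n-k}(\RR^{n-1}).$$
Integration over $s$ turns $\Theta_i$ into a linear functional on $\ca^{n-k}(\RR^{n-1})$ depending on $p$, that is, into an element of $\ca^{k-1}(\RR^{n-1})$. The latter space has a basis of the form $(D^2q_l)^{k-1}$, with quadratic polynomials $q_l$. Cut off the $q_l$ and apply (\ref{E:chart}). We obtain
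\begin{equation}\label{E:bumps}
\int\Omega\Theta_i=\sum_l\phi(f_{i,l,1},\dots,f_{i,l,k}).
\end{equation}
Here the number of terms is bounded, and the functions $f_{i,l,j}$ are homogeneous of degree one, are supported in the cone $\Gamma_i$ over $Q_i(3r)$, and have $C^2$ norm at most $C$ on $Q_i(3r)$.

By Lemma \ref{L:adapted}(2), the $g$-distance from $x$ to $sx$ is at most $C|\log s|$. So each $\Gamma_i$, $i\in J_m$, meets boundedly many of the others outside the origin. Split $J_m$ into a bounded number of classes within which the cones are disjoint. Fix a class and an index $l$, and put $F_1=\sum_i\pm f_{i,l,1}$ and $F_j=\sum_if_{i,l,j}$ for $j\ge2$. For suitable signs
$$\sum_i|\phi(f_{i,l,1},\dots,f_{i,l,k})|=\phi(F_1,\dots,F_k).$$
On the original unit sphere $|F_j|\le C2^{-m}$.

We have $\Lambda(0)=0$ and $c\|x\|-C\le\Lambda(x)\le2\|x\|$. So on the hypersurface $\Sigma=\{\Lambda=2^m\}$ both $\|x\|$ and $\la x,\nabla\Lambda\ra$ are comparable with $2^m$. Let $h$ be the function, homogeneous of degree one, which equals $2^m$ on $\Sigma$. It is the support function of a body in $2B$. On the tangent spaces of $\Sigma$,
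$$D^2h=\frac{2^m}{\la x,\nabla\Lambda\ra}\,g\ge cg,\qquad \pm D^2F_j\le Cg.$$
Both Hessians annihilate the radial direction. Hence $Ch$ and $Ch+F_j$ are support functions of bodies of bounded size, at Hausdorff distance at most $C2^{-m}$ from each other. The polarization formula gives $|\phi(F_1,\dots,F_k)|\le C\omega_\phi(2^{-m})$.

The set $J_0$ has boundedly many elements, and for them the adapted norms are comparable with the original one. Use a fixed partition of unity on the sphere and argue as for (\ref{E:bumps}). The integral over $s$ carries the weight $s^{k-1}$ and converges at $0$. This gives the bound $C\|\phi\|\le C\omega_\phi(1)$. \qed

\medskip
{\bf Proof of Proposition \ref{P:dini}.} Let $M$ be a large integer. Let $\zeta(x)=\zeta_0(2^{-M}\|x\|)$ be a smooth cut-off, equal to $1$ for $\|x\|\le2^M$ and to $0$ for $\|x\|\ge2^{M+1}$. Fix a smooth probability density $\rho$ supported in a small ball about $0$, and define
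$$\Psi_z(x)=x+\zeta(x)\theta(x)^{-1}z,\qquad \tilde T=\int\Psi_z^*T\,\rho(z)\,dz,\qquad \tilde\eta=\int\Psi_z^*\eta\,\rho(z)\,dz.$$
The map $\Psi_z$ has the same expression in adapted coordinates. By Lemma \ref{L:adapted}, $\rho$ can be chosen, depending only on $n$, so that $\Psi_z$ is $C^1$-close to the identity on each $Q_i(3r)$. Hence Lemma \ref{L:adapted}(3) gives $\int_{Q_i}|\tilde T|\le C$. Where $\zeta=1$, the substitution $z=\theta(x)(y-x)$ writes $\tilde T(x)$ as the integral of $T(y)$ against a smooth kernel with bounded derivatives. So $\|\chi_i\tilde T\|_{C^2}\le C$ for $i\in J_m$, $m<M$.

The form $\tilde\eta$ is smooth on $\RR^n$, equals $\eta$ outside a compact set, and satisfies $d\tilde\eta=\tilde T$. Replace each $h_{K_j}$ in the definition of $\eta$ by a smooth convex function which equals $h_{K_j}$ outside a compact set, and call the result $\eta_0$. Since $d\Omega=0$ and $\tilde\eta-\eta_0$ has compact support, the formula for the total mass gives
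$$\sum_i\int\Omega\chi_i\tilde T=\int\Omega\,d\eta_0=\sum_{j,l}c_jc_l'V(K_j[k],L_l[n-k])=\phi(T).$$
The terms with $i\in J_m$, $m\ge M+3$, vanish because $\Omega T=0$. By Lemma \ref{L:shell}, those with $m<M$ contribute at most $C\sum_m\omega_\phi(2^{-m})\le C\|\phi\|_D$.

Three shells remain. Let $\Omega_0=(D^2\|x\|)^{n-k}$. There is a constant $C_\phi$ such that $C_\phi\Omega_0\pm\Omega$ are positive, and so $|\Omega|\le CC_\phi\,\Omega_0I^k$ in adapted coordinates. The function $\Omega_0I^k$ is a non-negative polynomial of bounded degree divided by $\|x\|^{3(n-k)}$. Hence its supremum on $Q_i$ is at most $C$ times its integral against a fixed bump function in $Q_i$. Apply Lemma \ref{L:shell} to the Lipschitz valuation $V(\cdot[k],B[n-k])$, whose form is $\Omega_0$. Together with $\int_{Q_i}|\tilde T|\le C$, this shows that the three shells contribute at most $CC_\phi2^{-M}$. Let $M\to\infty$. \qed

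\section{The case $n=4,\ k=2$.}\label{S:four}

In this section and the next, $B$ is the unit ball of $\RR^3$, all matrices $A,T,S$ are symmetric, and $\la A,T\ra=\int\tr(A\,dT)$. For a convex function $v$ on $\RR^3$ let $\Cof v$ be the matrix-valued measure defined by $\tr(X\Cof v)=3X(D^2v)^2$. It is positive semi-definite and divergence free. For smooth $v$ its density is the cofactor matrix $\cof D^2v$. We deduce Proposition \ref{P:four} from the following result, proved in Section \ref{S:three}.

\begin{theorem}\label{T:three}
For every $M$ there are smooth matrix-valued functions $A$ and $T$ on $\RR^3$ such that:

(1) $A$ and $T-I$ are supported in the interior of $B$, $T\ge0$, and $\operatorname{div}T=0$;

(2) $|\la A,\Cof v\ra|\le(\diam K)^2$ for all $K\in\ck(\RR^3)$ and $v\in\cc(K)$;

(3) $\la A,T\ra\ge M$.
\end{theorem}

Fix such $A$ and $T$. For $K\in\ck(\RR^4)$ put $\phi^A(K)=\la A,\Cof h_K'\ra$. By (\ref{E:chart}) this is a valuation of the form $\phi_\beta$, and $\|\phi^A\|\le4$. Part (1) of Proposition \ref{P:four} is a consequence of the next lemma.

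\begin{lemma}\label{L:variation}
Let $\phi(K)=\phi^A(K)\pm\phi^A(-K)$. Then $\la A,T\ra\le4+C\var(\phi)$.
\end{lemma}
{\bf Proof.} Let $\lambda$ represent $\phi$, and let $\kappa<\infty$ be the corresponding supremum in the definition of $\var(\phi)$. We shall replace $\lambda$ by a smooth quadratic density and then apply Lemma \ref{L:duality}.

\emph{Step 1.} If $v$ is convex and piecewise linear, then $\Cof v=\sum_ew_e\,\tau_e\otimes\tau_e\,ds$. The sum is over the edges of the domains of linearity, $\tau_e$ is a unit vector along $e$, and $w_e$ is the area of $\pt v$ along $e$. For $v=h_P'$ the edges are the traces on $\{x_4=1\}$ of the normal cones of the $2$-faces $F$. Moreover $w_e=j\vol_2(F)$, where $j>0$ depends only on the line containing $e$. For a segment $\sigma\subset\RR^3$ let $\mu(\sigma)$ be $j^{-1}$ times the value of $\lambda$ on the cone over $\sigma\times\{1\}$. Then $\mu$ is additive along lines.

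Let $v\in\cc(B)$ be piecewise linear. For any finite family of non-overlapping segments $\sigma\subset sB$ lying in edges of $v$ we have
\begin{equation}\label{E:edges}
\sum_\sigma w_\sigma|\mu(\sigma)|\le C_s\kappa.
\end{equation}
Indeed, near $sB$ the function $v$ equals, up to a constant, $h_P'$ for a polytope $P$ of size at most $C_s$. Take a zonotope $Z$ whose normal fan cuts out the cones over the given segments. Apply the definition of $\kappa$ to $P+\eps Z$, and let $\eps\to0$.

Next let $\nu(\sigma)=\mu(\sigma)-\int_\sigma\la A\tau,\tau\ra\,ds$. We claim that for every parallelogram
\begin{equation}\label{E:parallelogram}
\sum_{\text{sides}}|\sigma|\,\nu(\sigma)=\sum_{\text{diagonals}}|\sigma|\,\nu(\sigma).
\end{equation}
Let $\Pi$ be its plane. Let $p$ be the continuous function on $\Pi$ which is $1$ at the centre, vanishes outside the parallelogram, and is affine on the four triangles. Extend $p$ to a compactly supported piecewise linear function on $\RR^3$, and then to $\RR^4$ by homogeneity and by zero. The result is $h_{P_1}-h_{P_2}$ for two polytopes. Let $Y\subset\RR^4$ be a segment orthogonal to $\Pi\times\{1\}$, and consider
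$$\phi(P_1+Y)-\phi(P_1)-\phi(P_2+Y)+\phi(P_2).$$
Expand it by (\ref{E:faces}) on a common refinement of the normal fans. The coefficient of a two-dimensional cone vanishes unless the cone lies in $Y^\perp$. In that case it is proportional to the jump across the cone of the derivative of $(h_{P_1}-h_{P_2})|_{Y^\perp}$. So the expression equals $\sum w_\sigma\mu(\sigma)$, summed over the sides and half-diagonals, with non-zero weights. By the definition of $\phi$ it also equals $\la A,\sum w_\sigma\tau\otimes\tau\,ds\ra$. The last measure is a combination of measures $\Cof v$, hence divergence free. This determines the weights up to a common factor: they are the lengths of the sides, and minus the lengths of the full diagonals. Thus (\ref{E:parallelogram}) holds. For the same reason this measure is a multiple of the planar measure $\cof D^2p$.

\emph{Step 2.} Since $\mu$ need not be measurable, we use Banach's integral $\int^*$. It is a positive translation invariant linear extension of the Riemann integral to all bounded functions with bounded support on $\RR^3$; it exists because the group of translations is abelian \cite{wagon}. For a smooth probability density $\rho$ supported in $B$ put
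$$\tilde\mu(\sigma)=\int^*\rho(y)\mu(\sigma-y)\,dy,\qquad \tilde A=A*\rho.$$
This makes sense by (\ref{E:edges}), and $\tilde\mu,\tilde A$ again satisfy (\ref{E:edges}) and (\ref{E:parallelogram}).

Let $\sigma$ have length $t\le1$. Apply (\ref{E:edges}) to $\lfloor1/t\rfloor$ consecutive translates of $\sigma-y$ along its line. By invariance, the integral of $|\mu(\sigma-y)|$ over a bounded set of $y$ is $O(t)$. Derivatives in $x$ of $\tilde\mu(\sigma+x)$ fall on $\rho$. Hence the functions $x\mapsto t^{-1}\tilde\mu([x,x+t\tau])$ are locally bounded together with all their derivatives, uniformly in $t$ and in the unit vector $\tau$. As $t\to0$ they converge almost everywhere on each line of direction $\tau$, by Lebesgue's differentiation theorem. So they converge everywhere to a smooth function $f(\cdot,\tau)$, and $\tilde\mu(\sigma)=\int_\sigma f(x,\tau)\,ds$.

Extend $f(x,\tau)-\la\tilde A(x)\tau,\tau\ra$ to an even function of $\tau\in\RR^3$, homogeneous of degree two. Shrinking the parallelogram in (\ref{E:parallelogram}) to $x$ shows that this function satisfies the parallelogram law. Being bounded on the unit sphere, it is a quadratic form $\la G(x)\tau,\tau\ra$, and $G$ is smooth. In orthonormal coordinates on $\Pi$, (\ref{E:parallelogram}) now reads
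$$\int_\Pi p\,(\pt_2^2G_{11}-2\pt_1\pt_2G_{12}+\pt_1^2G_{22})=0.$$
Since $p\ge0$ may have arbitrarily small support, the bracket vanishes on every plane. Thus the linearized sectional curvatures of the metric $I+tG$ vanish, and so does its linearized curvature tensor. By Saint-Venant's theorem $G$ is the symmetrized gradient of a vector field. Therefore $\la G,T-I\ra=0$.

\emph{Step 3.} Let $F=\tilde A+G$. By (\ref{E:edges}), the measure $\tr(F\Cof v)$ has variation at most $C\kappa$ in the interior of $3B$ for piecewise linear $v\in\cc(B)$. By weak continuity this holds for all $v\in\cc(B)$. Let $\chi\ge0$ be a cut-off equal to $1$ on $B$ and supported in $2B$. For smooth $v\in\cc(B)$ we have $\tr(TD^2v)\ge0$ and
$$\int\chi\tr(TD^2v)=-\int\la\nabla\chi,\nabla v\ra\le C.$$
Transfer $\chi F$ and $\chi T$ to $S^3$ through the chart, as fields of degrees $1$ and $2$. Their norms $\|\cdot\|_*$ are at most $C\kappa$ and $C$. Lemma \ref{L:duality} gives $\int_B|\tr(FT)|\le C\kappa$, and the same holds with $I$ in place of $T$. Hence $\la\tilde A,T-I\ra=\la F,T-I\ra\le C\kappa$. Let $\rho$ tend to the Dirac mass, and note that $\la A,I\ra=\la A,\Cof H\ra\le4$. \qed

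\medskip
{\bf Proof of Proposition \ref{P:four}(2).} The body $E=\{(y,t):-1/2\le t\le-|y|^2/2\}\subset\RR^4$ satisfies $h_E'=H$. Put $S=T-I$ and
$$\psi(K)=12V(K,K,E,E)-\int_{\RR^3}\la S\nabla h_K',\nabla h_K'\ra.$$
This is continuous and homogeneous of degree two. It is a valuation, because $h_{K\cup L}=\max(h_K,h_L)$ and $h_{K\cap L}=\min(h_K,h_L)$ when $K\cup L$ is convex. It is translation invariant because $\operatorname{div}S=0$. By (\ref{E:chart}) and integration by parts, if $f\ge0$ is smooth and $h$ is the support function of a smooth body, then
$$\psi(f,h)\ge\int_Bf'\tr(TD^2h')\ge0.$$
The first inequality is an equality, for arbitrary smooth $f$ and $h$, if $f$ is supported in the cone over $B\times\{1\}$. Since $\psi(L)-\psi(K)=\psi(h_L-h_K,h_L+h_K)$, the valuation $\psi$ is monotone. Fix a polytope $P$ which contains the unit ball of $\RR^4$ and for which $h_P'$ is affine on $B$. Then $\|\psi\|\le\psi(P)=12V(P,P,E,E)$, which is independent of $T$.

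Choose smooth functions $f_{ij},g_{ij}$ on $S^3$ such that $f_{ij}$ vanishes on the lower hemisphere, $f_{ij}'=A_{ij}$, and $g_{ij}'=x_ix_j/2$ on $B$. Define $\ell(\varphi)=\sum_{i,j}\varphi(f_{ij},g_{ij})$ for $\varphi\in\Val_2(\RR^4)$. Then $\ell(\psi)=\la A,T\ra\ge M$, while $\ell(V(\cdot,\cdot,L,L))=\phi^A(L)/12$. Let $M\to\infty$. \qed

\section{Convex functions on $\RR^3$.}\label{S:three}

It remains to prove Theorem \ref{T:three}. Write $|K|$ for the volume, and put
$$a(K,L)=V(K,K,L),\qquad b(K,L)=|K|^{2/3}|L|^{1/3}.$$
By Minkowski's inequality $b\le a$. We attach an extremal constant to each of these two functions. We then show that the two constants are equal, and that they differ if they are finite.

A \emph{majorant} is a continuous, monotone, translation invariant function $U\ge0$ on $\ck(\RR^3)$ which is homogeneous of degree two. A smooth compactly supported $A$ is \emph{$(U,\eta)$-admissible} if
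$$|\la A,\Cof v\ra|\le U(K)+\eta(\diam K)^2\quad\text{for all }K\text{ and all }v\in\cc(K).$$
It is enough to check this when $0\in K$ and $\diam K=1$. By locality, the inequality then holds as soon as $\pt v(W)\subset K$ for a neighbourhood $W$ of the support of $A$. For a body $L$ with interior points let $\ct(L)$ be the set of positive semi-definite measures $T=\Cof w+S$, where $w\in\cc(L)$ and $S$ is a divergence free measure with compact support. Define
$$\gamma(U,L)=\lim_{\eta\to0}\ \sup\{\la A,T\ra:\ A\text{ is }(U,\eta)\text{-admissible},\ T\in\ct(L)\}\in[0,\infty],$$
$$\gamma_a=\gamma(a(\cdot,B),B)/|B|,\qquad \gamma_b=\gamma(b(\cdot,B),B)/|B|\le\gamma_a.$$

The dilations $v_r(x)=rv(x/r)$, $A_r(x)=r^{-1}A(x/r)$, $T_r(x)=r^{-2}T(x/r)$ preserve slope bodies and pairings. For $g\in GL_3(\RR)$, replace $v$, $A$, $T$ by $v(g^\top x)$, $gA(g^\top x)g^\top$, $(\det g)^2g^{-\top}T(g^\top x)g^{-1}$. This maps slope bodies by $g$ and multiplies pairings by $|\det g|$. Hence
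\begin{equation}\label{E:ellipsoid}
\gamma(a(\cdot,E),E)=\gamma_a|E|\quad\text{for every ellipsoid }E.
\end{equation}

\begin{lemma}\label{L:normal}
Let $T\in\ct(B)$, let $A$ have compact support, and let $0<t<1$. For all small $r$ there is a divergence free measure $\tilde T\ge0$, equal to $I$ outside $B$, with $\la A_r,\tilde T\ra=t^2\la A,T\ra$. The measure $\tilde T-I$ has integral zero and variation at most $C$.
\end{lemma}
{\bf Proof.} Write $T=\Cof w+S$. Choose $s$ such that $tw+s>|x|$ near the supports of $A$ and $S$. Let $w_0=|x|$ on $B$ and $w_0=(1+|x|^2)/2$ outside $B$. The function $\tilde w=\max(w_0,tw_r+rs)$ equals $tw_r+rs$ near the supports of $A_r$ and $S_r$, and equals $w_0$ outside a ball of radius $O(r)$. Take $\tilde T=\Cof\tilde w+t^2S_r$. A compactly supported divergence free measure has integral zero, and the bound on the variation follows from $\tilde T\ge0$. \qed

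\medskip
If $\gamma_a=\infty$, then Theorem \ref{T:three} follows from this lemma and the bound $a(K,B)\le C(\diam K)^2$. One passes to $A_{r/2}$ and $\tilde T(2x)$, divides the former by a constant, and mollifies the latter. So we have to prove that $\gamma_a=\infty$.

A \emph{dissection} of a body $L$ is obtained in finitely many steps. In each step one of the current cells is cut by a plane into two cells with interior points. A dissection of $K$ is \emph{parallel} to it if it is obtained by the same sequence of steps, with parallel planes. The cells $K_i$ then correspond to the cells $L_i$ according to the sides of the planes.

\begin{lemma}\label{L:glue}
Let $(L_i)$ be a dissection of $L$. Let $U,U_i$ be majorants such that $\sum U_i(K_i)\le U(K)$ for every parallel dissection $(K_i)$ of any body $K$. Then $\gamma(U,L)\ge\sum\gamma(U_i,L_i)$.
\end{lemma}
{\bf Proof.} Let $N$ be the number of cells. Take $(U_i,\eta)$-admissible $A_i$ and $T_i=\Cof w_i+S_i\in\ct(L_i)$. After multiplying $T_i$ by a number close to $1$ we may assume that the slope body $L_i'$ of $w_i$ lies in the interior of $L_i$. Let $W$ be a ball containing the supports of all $A_i,S_i$ in its interior.

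Let $e_{i,1},e_{i,2},\dots$ be the signed distances to the successive planes which cut out $L_i$, taken positive on $L_i$. For large $q$ define $x_i$ and $c_i$ by
$$p_i(y):=\sum_lq^{N-l}e_{i,l}(y)=\la x_i,y\ra-c_i.$$
Let $i\ne j$, and let $u_{ij}$ be the unit normal of the cut separating $L_i$ from $L_j$, directed towards $L_i$. As $q\to\infty$ we have $|x_i-x_j|\to\infty$, the direction of $x_i-x_j$ tends to $u_{ij}$, and $p_i-p_j\to-\infty$ uniformly on $L_j'$.

Put $w(x)=\max_i(w_i(x-x_i)+c_i)$. For $z\in W$,
$$w_j(x_i-x_j+z)+c_j-c_i\le w_j(z)+\max_{L_j'}(p_i-p_j).$$
So for large $q$ the maximum defining $w$ is attained on $x_i+W$ by the $i$-th term. Hence $T=\Cof w+\sum S_i(\cdot-x_i)$ belongs to $\ct(L)$. With $A=\sum A_i(\cdot-x_i)$ we get $\la A,T\ra=\sum\la A_i,T_i\ra$.

It remains to see that $A$ is $(U,(N+1)\eta)$-admissible for large $q$. Otherwise there are $q\to\infty$, bodies $K^q\ni0$ of diameter $1$, and $v^q\in\cc(K^q)$ such that the convex hulls $K_i^q$ of $\pt v^q(x_i+W)$ satisfy $\sum U_i(K_i^q)\ge U(K^q)+\eta$. Pass to limits $K_i\subset K$ along a subsequence. By monotonicity of the subdifferential, $\la y-y',u_{ij}\ra\ge0$ for $y\in K_i$ and $y'\in K_j$. The bodies $K_i+\eps L_i$ have the same property and have interior points. So they lie in the cells of a parallel dissection of $K+\eps L$. Letting $\eps\to0$ gives $\sum U_i(K_i)\le U(K)$, a contradiction. \qed

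\medskip
For parallel dissections one has
\begin{equation}\label{E:loss}
a(K,L)-\sum_ia(K_i,L_i)\ge\frac13\sum_i\int_{K_i\cap\pt K}(h_L-h_{L_i})(u)\ge0,
\end{equation}
where $u$ is the outer normal. Indeed, $3a(K_i,L_i)=\int_{\pt K_i}h_{L_i}(u)$. The common boundary of $K_i$ and $K_j$ contributes its area times $h_{L_i}(-u_{ij})+h_{L_j}(u_{ij})$, and this is non-positive.

\begin{lemma}\label{L:simplex}
For every $0<\delta<1$ there is $\vartheta>0$ with the following property. Each body $L$ with interior points has a dissection $L_0,\dots,L_4$ with $|L_0|\ge\vartheta|L|$ such that all parallel dissections satisfy
$$a(K_0,L_0)\le b(K_0,L_0)+\delta\Big(a(K,L)-\sum_{i=1}^4a(K_i,L_i)\Big).$$
\end{lemma}
{\bf Proof.} Let $\Delta$ be a regular simplex inscribed in $B$. For a body $M$ with interior points let $s(M)$ be the area of the part of $\pt M$ where the outer normal is not a facet normal of $\Delta$. We claim that
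\begin{equation}\label{E:stability}
(1-\delta)a(M,\Delta)\le b(M,\Delta)+C_\delta s(M).
\end{equation}
Otherwise there are bodies $M_j$ of surface area $1$ with $s(M_j)\to0$ and $(1-\delta)a(M_j,\Delta)>b(M_j,\Delta)$. Any limit of their area measures is carried by the four normals and has centroid $0$. So it is the area measure of a dilate $t\Delta$, $t>0$. In particular the areas of the projections of $M_j$ are bounded below, and therefore the diameters are bounded. By Minkowski's uniqueness theorem, translates of $M_j$ converge to $t\Delta$. This is impossible, since $a(t\Delta,\Delta)=b(t\Delta,\Delta)>0$.

The lemma is affinely invariant, so by John's theorem we may assume $B\subset L\subset3B$. Cut out $L_0=\eps\Delta$ by the planes of its four facets. Then $s(K_0)$ is at most the area of $K_0\cap\pt K$, and $h_L-h_{L_0}\ge1-\eps$. By (\ref{E:stability}) and (\ref{E:loss}),
$$(1-\delta)a(K_0,L_0)\le b(K_0,L_0)+\frac{3C_\delta\eps}{1-\eps}\Big(a(K,L)-\sum_{i=0}^4a(K_i,L_i)\Big).$$
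Choose $\eps$ so that the fraction equals $\delta$. \qed

\begin{proposition}\label{P:equal}
$\gamma_b=\gamma_a$.
\end{proposition}
{\bf Proof.} Apply Lemma \ref{L:simplex} to $B$, set the cell $L_0$ aside, apply the lemma to the other four cells, and continue. After finitely many rounds the cells set aside have total volume at least $(1-\delta)|B|$. Add the inequalities of the lemma. The brackets telescope, and H\"older's inequality applies to the terms $b$. Hence the cells set aside satisfy
\begin{equation}\label{E:rigid}
\sum_ia(K_i,L_i)\le b(K,B)+\delta a(K,B).
\end{equation}
By (\ref{E:loss}) this remains true if these cells are dissected further. Every body has a dissection in which one cell contains its John ellipsoid and exceeds it arbitrarily little in volume. Repeating this on the remaining cells, we may assume that some of the cells in (\ref{E:rigid}) contain ellipsoids $E_i$ with $\sum|E_i|\ge(1-2\delta)|B|$.

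Use Lemma \ref{L:glue} with $U_i=a(\cdot,E_i)$ for these cells and $U_i=0$ for all others. Since $\ct(E_i)\subset\ct(L_i)$, (\ref{E:ellipsoid}) gives
$$\gamma(b(\cdot,B)+\delta a(\cdot,B),B)\ge(1-2\delta)\gamma_a|B|.$$
As $a(K,B)\le C(\diam K)^2$, the left side tends to $\gamma_b|B|$ when $\delta\to0$. \qed

\medskip
We now show that the gap in Minkowski's inequality leaves room for a non-trivial functional.

\begin{lemma}\label{L:gap}
There is a smooth $A_0\ne0$, supported in the interior of $B$, with $\tr A_0=0$ and $\operatorname{div}A_0=0$, such that for all $K$ and all $v\in\cc(K)$
$$|\la A_0,\Cof v\ra|+\int_B(\det D^2v)^{2/3}\le a(K,B).$$
\end{lemma}
{\bf Proof.} Put $p=\xi\times e_3$ and $P(\xi)=|\xi|^2p\otimes p-(\xi\times p)\otimes(\xi\times p)$. This polynomial is non-zero and satisfies $\tr P=0$ and $P\xi=0$. Let $A_0=P(\pt)\chi$, where $\chi\ne0$ is a test function in the interior of $B$. By mollification and Fatou's lemma it suffices to consider smooth $v$. Put
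$$\sigma_j(X)=X^jI^{3-j},\qquad W_j=\frac{V(K[j],B[3-j])}{|B|},\qquad s=\frac1{|B|}\int_B(\det D^2v)^{2/3}.$$
The mean of $\sigma_j(D^2v)$ over $B$ is at most $W_j$, by the formula for the total mass of $(D^2v)^j(D^2H)^{3-j}$. In particular $s\le W_3^{2/3}\le W_2$. We shall prove that $|\la A_0,\Cof v\ra|\le C(W_2-s)$, with $C$ depending on $A_0$. The lemma then follows by rescaling $A_0$.

If $W_2\ge2W_3^{2/3}$, this follows from $|\la A_0,\Cof v\ra|\le CW_2$. Otherwise normalize $W_3=1$, so that $1\le W_2\le2$. Minkowski's quadratic inequality gives $W_1\le W_2^2\le1+3(W_2-1)$. For $X\ge0$ let $t=\sigma_3^{1/3}$ and
$$G(X)=\sigma_1+\sigma_2+3\sigma_3+1-6\sigma_3^{2/3}=(\sigma_1-t)+(\sigma_2-t^2)+(t-1)^2(3t+1).$$
The three terms on the right are non-negative. The function $G$ vanishes only at $I$, satisfies $G\ge c|X-I|^2$ near $I$, and satisfies $G\ge\sigma_1+\sigma_2-C$. Hence $|\cof(X-I)|\le CG(X)$. Since $\tr A_0=0$,
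$$\tr(A_0\cof(X-I))=\tr(A_0\cof X)+\tr(A_0X).$$
For $X=D^2v$ the last term has integral zero, because $\operatorname{div}A_0=0$. Therefore
$$|\la A_0,\Cof v\ra|\le C\int_BG(D^2v)\le C|B|(W_1+W_2+4-6s)\le6C|B|(W_2-s).$$
\qed

\begin{proposition}\label{P:gain}
If $\gamma_b<\infty$, then for all small $\eps>0$
$$\gamma_a|B|\ge\eps\int|A_0|^2+\gamma_b\int_B\det(I+\eps A_0)^{1/3}.$$
\end{proposition}
{\bf Proof.} Let $T_0=I+\eps A_0\ge I/2$, and fix $\eta>0$. A \emph{packing} is a finite disjoint family of ellipsoids $E_i=x_i+\rho_ig_iB\subset B$, where $\det g_i=1$ and $g_ig_i^\top$ is proportional to $T_0(x_i)$. Its mesh is $\max\rho_i$. We claim that if the mesh is small enough, then
\begin{equation}\label{E:packing}
|\la A_0,\Cof v\ra|+\sum_i|\pt v(x_i)|^{2/3}|E_i|^{1/3}\le a(K,B)+\eta
\end{equation}
for all $K\ni0$ of diameter $1$ and all $v\in\cc(K)$.

Suppose not. Take counterexamples with mesh tending to zero, whose bodies and functions converge to $K$ and $v$. For a continuous $f>0$ on $B$, the sum in (\ref{E:packing}) is at most
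$$\sum_i\Big(\tfrac23f(x_i)|\pt v(x_i)|+\tfrac13f(x_i)^{-2}|E_i|\Big).$$
Hence along the counterexamples its upper limit is at most $\frac23\int_Bf\,(D^2v)^3+\frac13\int_Bf^{-2}$. By approximation this bound also holds for Borel functions $f$ bounded away from $0$ and $\infty$. Its infimum over such $f$ is $\int_B(\det D^2v)^{2/3}$. This contradicts Lemma \ref{L:gap} and proves the claim.

Put $t_i=(1-\eta)\det T_0(x_i)^{1/3}$. By Vitali's theorem we can fix a packing of mesh less than $\eta$ which satisfies (\ref{E:packing}), covers $B$ up to a set of measure $\eta$, and has $T_0\ge t_ig_ig_i^\top$ on $E_i$. Next take $\eta'>0$ small. By the definition of $\gamma_b$ and Lemma \ref{L:normal}, there is a $(b(\cdot,B),\eta')$-admissible $A$ such that for all small $r$ the corresponding $\tilde T$ satisfies $\la A_r,\tilde T\ra\ge\gamma_b|B|-\eta$. With $y=g_i^{-1}(x-x_i)/\rho_i$ define
$$A^{(i)}(x)=g_i^{-\top}A_r(y)g_i^{-1},\qquad S^{(i)}(x)=g_i(\tilde T-I)(y)g_i^\top,$$
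$$A'=A_0+\sum_iA^{(i)},\qquad T'=\Cof H+\eps A_0+\sum_it_iS^{(i)}.$$
The measures $\eps A_0$ and $S^{(i)}$ are divergence free and compactly supported. On $E_i$,
$$T'=(T_0-t_ig_ig_i^\top)+t_ig_i\tilde T(y)g_i^\top\ge0.$$
Hence $T'\in\ct(B)$.

We have $\la A^{(i)},\Cof v\ra=\rho_i\la A_r,\Cof v^{(i)}\ra$, where $v^{(i)}(y)=v(x_i+\rho_ig_iy)/\rho_i$. For $\diam K=1$ and $v\in\cc(K)$ this is at most $|K_i|^{2/3}|E_i|^{1/3}+C\eta'$ in absolute value, where $K_i$ is the convex hull of the image under $\pt v$ of a ball of radius $O(r)$ about $x_i$. If $r\to0$ and the functions converge to $v$, then every limit of the $K_i$ lies in $\pt v(x_i)$. So by (\ref{E:packing}) and compactness, $A'$ is $(a(\cdot,B),2\eta)$-admissible if first $\eta'$ and then $r$ are small enough.

Finally we compute the pairing. The measure $S^{(i)}$ has integral zero and variation at most $C|E_i|$, so $\la A_0,T'\ra=\eps\int|A_0|^2+O(\eta)$. Since $\int|A_r|=O(r^2)$, we also have $\la A^{(i)},T'\ra=t_i\rho_i^3\la A_r,\tilde T\ra+O(r^2)$. Thus for small $r$
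$$\la A',T'\ra\ge\eps\int|A_0|^2+\gamma_b\sum_it_i|E_i|-O(\eta).$$
Let $\eta\to0$. \qed

\medskip
{\bf Proof of Theorem \ref{T:three}.} Suppose that $\gamma_a<\infty$. Since $\tr A_0=0$, we have $\det(I+\eps A_0)^{1/3}\ge1-C\eps^2$. Propositions \ref{P:equal} and \ref{P:gain} give $\eps\int|A_0|^2\le C\gamma_a\eps^2$ for all small $\eps>0$. This is impossible because $A_0\ne0$. Hence $\gamma_a=\infty$, and the theorem follows as explained after Lemma \ref{L:normal}. \qed

\end{document}
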